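\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}{Corollary}
\theoremstyle{definition}
\newtheorem{Def}{Definition}

\def\eps{{\varepsilon}}
\def\K{{\mathbb K}}
\def\SL{{\mathrm{SL}}}

\begin{document}

\title{Veech groups are not computable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that no algorithm determines the Veech group of a compact translation surface given by polygons with algebraic vertices. Within a single stratum and over a single number field, it is undecidable whether this group is trivial. Affine equivalence of translation surfaces is undecidable as well. The proof runs a counter machine inside a continued fraction expansion of an algebraic direction, in such a way that halting makes the direction parabolic.
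\end{abstract}

\maketitle

\section{Introduction and Main Results}

We give a negative answer to the question of whether there is an algorithm that finds the Veech group of a general translation surface, see \cite{HMSZ}, \cite{We}. Recall that the Veech group $\Gamma(X)\subset \SL_2(\mathbb R)$ consists of the derivatives of the orientation preserving affine diffeomorphisms of $X$. All of our surfaces are compact and connected. A surface is {\em given over} a real number field $\mathbb L$ if it is presented by polygons with vertices in $\mathbb L^2$, together with their side pairings.

\begin{Thm}\label{t:group}
Let $E\subset \mathbb N$ be recursively enumerable. There are a real number field $\mathbb L$, a stratum $\mathcal H$, and a computable sequence of surfaces $X_k\in\mathcal H$ given over $\mathbb L$, such that $\Gamma(X_k)$ is generated by a parabolic element if $k\in E$, and is trivial if $k\notin E$.

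In particular, for suitable $\mathbb L$ and $\mathcal H$, no algorithm decides whether a surface in $\mathcal H$ given over $\mathbb L$ has trivial Veech group.
\end{Thm}

The elements of $\Gamma(X)$ up to any given norm can be listed \cite{ESS}. Non-triviality of the Veech group is therefore exactly as hard as the halting problem, and we also obtain the following.

\begin{Cor}
The least norm of a non-trivial element of $\Gamma(X)$, when there is one, is not bounded by any computable function of a presentation of $X$.
\end{Cor}

One also cannot recognize when two surfaces have the same $\SL_2(\mathbb R)$-orbit.

\begin{Thm}\label{t:equiv}
There is a real number field $\mathbb L$ for which no algorithm decides whether two translation surfaces given over $\mathbb L$ are affinely equivalent.
\end{Thm}

Both results come from a statement about the expansion of a single algebraic direction. A parabolic element requires a decomposition into cylinders whose moduli are commensurable. The surface must be written down before anything is known about the computation that produces these cylinders, so their moduli have to be controlled in advance.

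\begin{Thm}\label{t:direction}
Let $E\subset\mathbb N$ be recursively enumerable, and let $p$ be a sufficiently large prime. There is a computable sequence of translation surfaces $S_k$, all glued in the same pattern from rectangles with side lengths in $\K=\mathbb Q(\cos \pi/p)$, such that:
\begin{enumerate}
\item if $k\in E$, the direction of slope one decomposes $S_k$ into $[\K:\mathbb Q]$ cylinders of equal modulus;
\item if $k\notin E$, then $S_k$ has no closed trajectory of slope one.
\end{enumerate}
\end{Thm}

The genus and the prime $p$ given by the proof are very large, and we do not estimate them.

\subsection{Related work}
Schmith\"usen \cite{Sc} showed how to compute the Veech group of a square-tiled surface. General procedures are due to Bowman \cite{Bo}, Smillie and Weiss \cite{SW}, Broughton and Judge \cite{BJ}, Mukamel \cite{Mu}, and Edwards, Sanderson and Schmidt \cite{ESS}. The last of these, for instance, lists the elements of the group and has a stopping condition that is met exactly when the group is a lattice. Theorem~\ref{t:group} shows that there can be no stopping condition in general, even for groups known to be cyclic.

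Our starting point is the work of Hubert and Schmidt \cite{HS} on approximation of algebraic directions. They show that traces in a Veech group dominate their Galois conjugates. On a Veech surface they deduce a growth bound for the expansion of any algebraic direction outside of the trace field. When the trace field is quadratic, the directions inside it are all parabolic \cite{Ca}, \cite{Mc}. In higher degree this can fail \cite{AS}, \cite{Wi}, and no general test for parabolic directions is known. Theorem~\ref{t:direction} rules out such a test for arbitrary surfaces over a number field. It does not settle the question for Veech surfaces. Domination enters our proof in the converse direction to \cite{HS}: an algebraic integer that strongly dominates its conjugates is represented by a matrix of positive integers, and thus by intersection numbers of curves.

Our surfaces come from Thurston's construction \cite{Th}. Apart from a reflection, the expansion that we use is the inverse of the action of Dehn twists on weights in Penner's construction \cite{P}. Pairing a period class with its Galois conjugates is a technique from \cite{Mc}, \cite{CS}, and restricting a Veech group by means of its periods goes back to \cite{KS}. The model for undecidability of an arithmetic iteration is Conway's theorem on generalized Collatz maps \cite{Co}. Tan and Wang \cite{TW} have recently used Rauzy induction in a different way, to prove undecidability of a problem on timed automata.

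\subsection{Outline}
Section~\ref{s:back} collects background. In Section~\ref{s:prog} we rewrite a counter machine as a finite list of linear substitutions depending on a small parameter $\eps$. Section~\ref{s:real}, the main part of the paper, realizes any such list by a subtractive algorithm. In Section~\ref{s:dom} we take $\eps$ to be an algebraic unit and prove Theorem~\ref{t:direction}. The other two theorems are deduced in Section~\ref{s:und}.

\section{Background}\label{s:back}

\subsection{Translation surfaces}\label{ss:flat}
By Veech \cite{V}, the group $\Gamma(X)$ is discrete, and the direction fixed by a parabolic element decomposes $X$ into cylinders. Conversely, if $X$ decomposes into parallel cylinders of equal modulus, then one Dehn twist in each of them defines an affine diffeomorphism with parabolic derivative.

By Masur and Smillie \cite{MS}, a surface with singularities has a (Delaunay) triangulation by saddle connections whose lengths are bounded in terms of the area and of the length of the shortest saddle connection. Thus a stratum contains only finitely many surfaces with a given area and a given set of saddle connection vectors.

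\subsection{Thurston's surfaces and a subtractive algorithm}
Let $N=(N_{ij})$ be a matrix of positive integers, and let $a=(a_i)$ and $b=(b_j)$ be non-zero vectors with non-negative entries. For each pair $(i,j)$ take $N_{ij}$ rectangles of height $a_i$ and width $b_j$. Fix cyclic orders on each {\em row} (the rectangles with given $i$) and on each {\em column} (those with given $j$). Omit degenerate rectangles, glue right sides to left sides along the rows, and glue tops to bottoms along the columns. We denote the resulting translation surface by $S(a,b)$. Row $i$ is a horizontal cylinder of circumference $(Nb)_i$, and column $j$ is a vertical cylinder of circumference $(N^{t}a)_j$.

\begin{Def}
An {\em $N$-move} replaces $a$ by $\pm(a-DNb)$, or $b$ by $\pm(b-DN^ta)$, where $D$ is a diagonal integer matrix and the new vector is required to be non-negative. We use the same term when $N$ has positive real entries.
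\end{Def}

A {\em band} of slope $\pm1$ is a maximal open cylinder of closed trajectories of that slope containing no corner of a rectangle. Its {\em flux} is the common length of the intervals in which it crosses the sides of the rectangles.

\begin{Lem}\label{l:moves}
Suppose that $a$ and $b$ have positive entries.
\begin{enumerate}
\item If an infinite sequence of moves leads through pairs of non-zero vectors tending to $(0,0)$, then $S(a,b)$ has no closed trajectory of slope one.
\item If a finite sequence of moves leads through pairs of non-zero vectors and then to $(0,b^*)$, then $S(a,b)$ decomposes into bands of slope one, and their fluxes are the non-zero entries of $b^*$.
\end{enumerate}
\end{Lem}

\begin{proof}
Trajectories of slope $\delta=\pm 1$ carry the bottom of row $i$ to its top by the rotation through $\delta a_i$ modulo $(Nb)_i$. If $a'=\pm(a-DNb)$, then slope $\pm\delta$ on $S(a',b)$ gives the same rotations. When $a_i'=0$ the rotation is trivial, so the bottom of each rectangle of that row is carried onto its top without meeting a corner. Omitting the row merely omits this passage from the return map to the horizontal sides. Thus the bands of the two surfaces correspond, with equal fluxes, and they fill one surface if and only if they fill the other. The same holds for moves on $b$.

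A closed trajectory gives a band, whose flux is at most $\max_j b_j$ at every stage. This proves (1). In case (2), all rotations are trivial just before the last move. Each column then accounts for exactly one band, of flux $b_j^*$.
\end{proof}

\subsection{Counter machines}\label{ss:machines}
By Minsky \cite[Chapter 14]{Mi}, for each recursively enumerable set $E$ there is a machine with two counters which, started with contents $(2^k,0)$, halts if and only if $k\in E$. We may assume that it empties both counters before halting. By inserting idle states, we may also assume that it attends to the two counters alternately.

The machine then has the following form. The finite set of states is $\mathcal Q_0\sqcup\mathcal Q_1$. The initial state $q_0$ and the halting state $h$ lie in $\mathcal Q_0$. Each $q\in\mathcal Q_c$ other than $h$ has an increment $e(q)\in\{-1,0,1\}$ and two successors $f_0(q),f_+(q)\in\mathcal Q_{1-c}$. Starting from $\nu_0=2^k$ and $\nu_1=0$, the computation is
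\[
\nu_{j+2}=\nu_j+e(q_j),\qquad
q_{j+1}=\begin{cases} f_0(q_j)&\text{if }\nu_j=0,\\ f_+(q_j)&\text{if }\nu_j>0.\end{cases}
\]
No $\nu_j$ is negative, and $q_j=h$ implies $\nu_j=\nu_{j+1}=0$.

\section{Machines as linear substitutions}\label{s:prog}

\subsection{Programs}
Let $\eps$ be an indeterminate, and set
\[ R=\{f\in\mathbb Q[\eps] \mid f(1)\in\mathbb Z\}. \]
We use the following properties of this ring freely. One has $R/\eps^kR=\mathbb Q[\eps]/(\eps^k)$, and each class modulo $\eps^k$ has a representative with any prescribed integer value at $\eps=1$. An element with non-zero constant term is invertible modulo $\eps^k$. An element is divisible in $R$ by a positive integer if and only if its value at $\eps=1$ is.

We work with linear forms in variables $z$ and $s=(s_1,\dots,s_r)$. Put
\[ \zeta=(1-\eps^2)z. \]
Given $i\in\{1,\dots,r\}$, let $\tilde s$ be obtained from $s$ by subtracting $\zeta$ from $s_i$, and let
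\[ \Lambda_k=R\,\eps^kz+R\,\tilde s_1+\dots+R\,\tilde s_r . \]
We suppress the dependence on $i$; the module $\Lambda_0$ does not depend on it. Note that $\eps\Lambda_k\subset\Lambda_{k+1}\subset\Lambda_k$.

\begin{Def}
A {\em program} consists of an {\em instruction} for each $i$, namely a basis $(z',s')$ of $\Lambda_{14}$ with $z'\in\eps^{14}z+\eps^{15}\Lambda_0$. We require that there be a linear form $\ell(s)$ with integer coefficients such that, at $\eps=1$,
\begin{equation}\label{e:ell}
\ell(s')=\ell(s)\quad\text{for } i<r,\qquad\qquad z'=\ell(s)\quad\text{for } i=r.
\end{equation}
\end{Def}

Now give $\eps$ a real value in $(0,1/2]$. Instruction $i$ is {\em ready} at a real point $(z,s)$ with $z>0$ if $|\tilde s_j|\le\eps^{15}z$ for all $j$. A {\em run} is a sequence of points with $z>0$, each obtained from its predecessor either by {\em waiting}, $(z,s)\mapsto(\eps^2z,s)$, or by a ready instruction $i<r$, $(z,s)\mapsto(z',s')$. An infinite run must use infinitely many instructions and tend to $0$. A finite run must end at a point where instruction $r$ is ready and has $s'=0$; the value of $z'$ there is its {\em output}.

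One may think of $z$ as a decreasing clock, and of $s_i$ as an alarm that calls instruction $i$ when the clock comes down to its size.

\subsection{Simulating a machine}

\begin{Lem}\label{l:sim}
For each machine as in Section~\ref{ss:machines} there are a program and a computable sequence of points in $\mathbb Z[\eps]^{r+1}$ with the following property. For any $\eps\in(0,1/2]$, the $k$-th point starts an infinite run if $k\notin E$. If $k\in E$, it starts a finite run whose output is a power of $\eps$.
\end{Lem}

\begin{proof}
Put $\tau=\eps^{16}$. The variables $s_i$ are named $P_c,\hat P_c$ (for $c=0,1$), $U_q$ (for all states $q$) and $W_q$ (for $q\ne h$), with $s_r=U_h$. Each instruction $i<r$ first subtracts $\zeta$ from $s_i$, then performs the operations below in order, and finally multiplies $z$ by $\eps^{14}$. Here $q\in\mathcal Q_c$.
\begin{itemize}
\item[$P_c$:] Exchange $P_c$ and $\hat P_c$.
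\item[$\hat P_c$:] Do nothing. (This instruction is never called.)
\item[$U_q$:] Add $\frac{\tau^3-\tau^{3+2e(q)}}{1-\eps^2}\hat P_c$ to $z$. Subtract $\tau^3\hat P_c$ from $U_q$. Add $\tau^3P_{1-c}$ to $U_{f_0(q)}$. Add $\tau^2(1-\eps^2)z$ to $W_q$. Exchange $P_c$ and $\hat P_c$.
\item[$W_q$:] Add $\tau^3P_{1-c}$ to $U_{f_+(q)}$, and subtract it from $U_{f_0(q)}$.
\end{itemize}
Each of these gives a basis of $\Lambda_{14}$ of the required kind.

Take $\ell=P_0+\hat P_0$. For instruction $r$ put
\[ Z=\zeta+\tau^3\ell,\qquad z'=\eps^{14}Z, \]
and let $s'$ consist of the three forms
\[ \frac{1-\tau^8}{1-\eps^2}\,\ell-\tau^5z,\qquad P_1-\tau Z,\qquad U_h-\zeta-\tau^8Z, \]
together with the variables other than $\hat P_0,P_1,U_h$. The substitution taking $(z,\ell)$ to $Z$ and the first of these forms has determinant one, and it follows that $(z',s')$ is a basis of $\Lambda_{14}$. Since $\zeta$ vanishes at $\eps=1$, condition \eqref{e:ell} holds.

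Let one unit of time consist either of eight waits, or of an instruction followed by one wait. Put $T_0=0$ and $T_{j+1}=T_j+4+2\nu_j$. The numbers $g_j=T_{j+2}-T_j\ge 8$ satisfy $g_{j+1}=g_j+2e(q_j)$. We construct a run such that at time $T_j$, with $c\equiv j \pmod 2$,
\begin{equation}\label{e:config}
\begin{gathered}
\zeta=\tau^{T_j}(1-\tau^{g_j}),\qquad P_c=\tau^{T_j},\\
P_{1-c}=\tau^{T_{j+1}},\qquad U_{q_j}=\tau^{T_j+3}.
\end{gathered}
\end{equation}
All other variables are zero at that time, except that $W_{q_{j-1}}=\tau\zeta$ if $j\ge1$ and $\nu_{j-1}=0$. The case $j=0$ defines the initial point.

At time $T_j$ call instruction $P_c$. It leaves $P_c=0$ and $\hat P_c=\tau^{T_{j+2}}$. If $\nu_{j-1}=0$, call $W_{q_{j-1}}$ at time $T_j+1$. Because $P_c=0$, its only effect on $s$ is to erase $W_{q_{j-1}}$.

Suppose that $q=q_j\neq h$, and call $U_q$ at time $T_j+3$. Subtracting $\zeta$ from $U_q$ leaves $\tau^3\hat P_c$, so the instruction erases $U_q$. It replaces the factor $1-\tau^{g_j}$ of $\zeta$ by $1-\tau^{g_{j+1}}$. It sets $U_{f_0(q)}=\tau^{T_{j+1}+3}$, $P_c=\tau^{T_{j+2}}$ and $\hat P_c=0$, and gives $W_q$ the value that $\zeta$ will have at time $T_j+5$. If $\nu_j=0$, we now have \eqref{e:config} for $j+1$. If $\nu_j>0$, then $T_j+5<T_{j+1}$. At time $T_j+5$ we call $W_q$, which erases $W_q$ and transfers the contents of $U_{f_0(q)}$ to $U_{f_+(q)}$. Again we arrive at \eqref{e:config} for $j+1$.

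If $q_j=h$, then $c=0$ and $g_j=8$. At time $T=T_j+3$ one has $\ell=\tau^{T+5}$, $P_1=\tau^{T+1}$ and $U_h=Z=\tau^T$. Hence $s'=0$ and $z'=\eps^{14}\tau^T$.

Whenever an instruction is called, say at time $T$, we have $z\ge\tau^T/2$ and $0\le\tilde s_j\le\tau^{T+1}$ for all $j$. Thus it is ready.
\end{proof}

\section{Realizing programs by moves}\label{s:real}

\begin{Prop}\label{p:real}
For each program there are finite sets $A$ and $B$, an element $*\in B$, a positive integer $n$, an $A\times B$ matrix $\Omega$, and vectors $a\in\Lambda_0^A$ and $b\in\Lambda_0^B$ with the following properties. The entries of $\eps\Omega$ lie in $R$ and have constant term $1/n$. For all sufficiently small $\eps>0$, the values of $a$ and $b$ at the first point of any run are positive, and from these values:
\begin{enumerate}
\item if the run is infinite, $\Omega$-moves lead through pairs of non-zero vectors tending to $(0,0)$;
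\item if the run has output $z'$, $\Omega$-moves lead through pairs of non-zero vectors to $(0,b^*)$, where $b^*$ has entry $\eps z'$ at $*$ and vanishes elsewhere.
\end{enumerate}
\end{Prop}

A wait will take two moves and an instruction fourteen, with a fifteenth for the last instruction. Odd moves change $a$ and even moves change $b$. The fifth move of each instruction has the minus sign, and all others have the plus sign.

We first choose, as linear forms, all the intermediate weights $x$ and the circumferences $y$ that are subtracted from them. Only afterwards do we solve for $\Omega$. The obstacle is that $\Omega$ and $\Omega^t$ are both prescribed, which imposes the identity \eqref{e:gram} below. Most of this identity can be arranged by using the circumferences of the weights that are not moving. What remains is adjusted at the fifth move.

\subsection{Histories and registers}
An {\em $A$-history} $x$ consists of a form $x_0\in\Lambda_0$ and forms $x_k^i\in\Lambda_k$, for $1\le i\le r$ and $k=2,4,\dots,14$. A {\em $B$-history} consists of a form $x_1\in\eps\Lambda_0$ and forms $x_k^i\in\Lambda_k$, for $k=3,5,\dots,15$. They are subject to
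\begin{gather*}
x_2^i-x_0\in Rz,\qquad x_{15}^r\in R\,\eps z',\\
x^i_{14}=x_0(z',s')\quad\text{and}\quad x^i_{15}=x_1(z',s')\qquad\text{for } i<r.
\end{gather*}
We put $x^i_0=x_0$ and $x^i_1=x_1$. The superscript $0$ refers to waiting: $x_2^0=x_0(\eps^2z,s)$ and $x_3^0=x_1(\eps^2z,s)$. When an instruction is fixed, we drop the superscript.

The histories form free $R$-modules $H_A$ and $H_B$. As {\em coordinates} we take the coefficients of $x_0$ and of $x_1/\eps$ in the basis $(z,s)$; the coefficient of $\eps^2z$ in each $x_2^i$; all coefficients of the $x^i_k$ for $3\le k\le13$ and of $x^r_{14}$; and the coefficient of $\eps z'$ in $x_{15}^r$. Here the coefficients of $x_k^i$ refer to the basis $(\eps^kz,\tilde s)$.

The {\em steps} are the pairs $t=(i,k)$ with $1\le i\le r$ and $1\le k\le14$, the pair $(r,15)$, and the waiting steps $(0,1)$ and $(0,2)$. We call $k$ the {\em index} of $t$. Steps of odd index belong to side $A$, and the others to side $B$. For a history $x$ on the side of $t$, let
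\[
\delta_tx=\begin{cases}
x^i_{k-1}-x^i_{k+1}& \text{if } k\ne5,15,\\
x^i_4+x^i_6& \text{if } k=5,\\
x^r_{14}\big|_{s'=0}\in Rz'& \text{if } k=15.
\end{cases}
\]
For a history $y$ on the other side, or a multiple of one by $\eps^{-1}$, let $y_t=y^i_k$.

If $u$ is a coordinate, with corresponding basis vector $e_u$, let $\mathcal T(u)$ be the set of steps with $(e_u)_t\neq0$. Either this is a single step, or all of its steps have index $1$, $2$ or $14$. For fixed $t$, the non-zero forms $(e_u)_t$ are linearly independent.

Let $n$ be a positive integer, to be chosen later, and put $m=(\eps^{-1}-\eps)/n$. On each side define $y^\circ\in\eps^{-1}H$ by
\begin{gather*}
y^\circ_k=\eps^{k-1}\zeta\quad(k\le13,\ k\ne4),\qquad
y_4^\circ=\eps^3(1+\eps^4+\eps^6)\zeta,\\
y_{14}^\circ=(\eps^{-1}-\eps)z',\qquad y^\circ_{(r,15)}=m\eps z'.
\end{gather*}
All of these forms vanish at $\eps=1$.

\begin{Def}
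A {\em register} on a given side consists of a history $x$ on that side, a history $\psi$ on the other side, and integer {\em exponents} $D_t\ge0$, such that $y=y^\circ+\psi$ satisfies
\begin{equation}\label{e:reg}
\delta_tx=D_t\,y_t
\end{equation}
at all steps of the given side. The register is {\em idle} at $t$ if $D_t=0$. The data $(\psi,D)$, or the register, are {\em admissible} if:
\begin{itemize}
\item in each instruction, $\psi_t\in R\eps^7z$ at index $1$, and $\psi_t\in\Lambda_7$ at indices $2,\dots,7$;
\item $D_t\psi_t=0$ at the waiting step;
\item $D_t\ge1$ at all steps of index $5$, and at all steps of some index $\kappa\in\{8,\dots,13\}$ belonging to the given side.
\end{itemize}
\end{Def}

\subsection{A supply of registers}

\begin{Lem}\label{l:exist}
Let $(\psi,D)$ be admissible, with $D_t=1$ at the steps of index $\kappa$. After changing $\psi$ at these steps only, there is a register with these data. One may prescribe the values at $\eps=1$ of the coefficients of $s$ in $x_0$ or $x_1$. One may also prescribe $x_{15}^r$, or the part of $x_{14}^r$ that involves $s'$.

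Suppose that $\psi$ and all that is prescribed vanish at $\eps=1$, and that the waiting exponent is zero. Then any positive exponents are allowed at index $\kappa$, and $x$ and $y$ vanish at $\eps=1$.
\end{Lem}

\begin{proof}
Put $x_0=D_{(0,1)}z+\alpha\cdot s$, or $x_1=\eps(D_{(0,2)}z+\alpha\cdot s)$, with $\alpha\in R^r$. Then \eqref{e:reg} holds at the waiting step. Fix an instruction $i$. Its last form, $x_{14}$ or $x_{15}$, is now determined; for $x^r_{14}$ we use \eqref{e:reg} at $(r,15)$. Solve \eqref{e:reg} forwards as far as $x_{\kappa-1}$, and backwards as far as $x_{\kappa+1}$. Since $y_k\in\Lambda_{k-1}$, we have $x_k\in\Lambda_k$ for $k>\kappa$.

It remains to arrange that
\[ x_{\kappa-1}\equiv D_{(i,\kappa)}\,y^\circ_\kappa \pmod{\Lambda_\kappa}. \]
This is a congruence modulo $\eps^\kappa$ on the coefficient of $z$, in the variables $(z,\tilde s)$. It prescribes $(1-\eps^2)\alpha_i$ modulo a power of $\eps$ and does not involve the other $\alpha_j$. It can therefore be solved with any value of $\alpha_i$ at $\eps=1$. Reading \eqref{e:reg} backwards now gives $x_k\in\Lambda_k$ for $k<\kappa$, and \eqref{e:reg} at index $\kappa$ defines $\psi_\kappa\in\Lambda_\kappa$. Under the last hypotheses of the lemma, the form to be divided by $D_{(i,\kappa)}$ vanishes at $\eps=1$, so the division is possible.
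\end{proof}

Let $H^\flat$ denote $H_A$ on side $A$, and the submodule of $H_B$ where $x^r_{15}=0$ on side $B$.

\begin{Lem}\label{l:span}
Fix a side. Let $\mathcal T$ be either empty, or a set $\mathcal T(u)$ of steps of this side not of index $5$. Then the module
\[ \{\xi\in H^\flat\mid\delta_t\xi=0\text{ for all } t\in\mathcal T\} \]
is generated by the histories of finitely many admissible registers that are idle on $\mathcal T$. Their exponents are at most $2$, and their number is bounded independently of $n$.
\end{Lem}

\begin{proof}
Of the three indices in $\{8,\dots,13\}$ on our side, choose two, $\kappa$ and $\kappa'$, that do not occur in $\mathcal T$. We apply Lemma~\ref{l:exist}, always with histories in $H^\flat$. Let $x^\kappa$ be a history obtained from $\psi=0$, with exponent one at indices $\kappa$ and $5$, and zero elsewhere.

Let $t\notin\mathcal T$ have index $k\ne\kappa$. Raise $D_t$ by one and subtract $x^\kappa$ from the resulting history. This gives an element with $\delta_t=y_t^\circ$. Next take $D_t=1$ and compare the histories for $\psi_t=\varphi$ and for $\psi_t=0$. This gives an element with $\delta_t=\varphi$. Here $\varphi$ runs through a basis of the module in the middle column below.
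\[
\begin{array}{c|c|c}
\text{step}&\varphi&\text{target of }\delta_t\\ \hline
\text{waiting}&0&R\,y^\circ_t\\
k=1&R\,\eps^7z&Rz\\
2\le k\le14&\Lambda_{\max(k,7)}&\Lambda_{k-1}\\
k=15&R\,\eps z'&Rz'
\end{array}
\]
In each case, $y^\circ_t$ and the middle column generate the last column. For all of these elements, $\delta$ vanishes at the other steps of index different from $\kappa$, and takes values in $\Lambda_\kappa$ at index $\kappa$.

Now take $\xi$ in the module of the statement. The same construction with $\kappa'$ in place of $\kappa$ gives elements with $\delta_t=y^\circ_t$ at any one step $t$ of index $\kappa$, and with $\delta=0$ at the other steps of that index. Subtracting multiples of these, we may assume that $\delta_t\xi\in\Lambda_\kappa$ at index $\kappa$. Subtracting multiples of the elements first constructed, we may assume that $\xi$ lies in
\[ \Xi=\{\xi\in\Xi_0\mid \delta_t\xi\in\Lambda_\kappa\text{ at index }\kappa\}, \]
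where $\Xi_0\subset H^\flat$ is the common kernel of the $\delta_t$ of index other than $\kappa$. For $\xi\in\Xi$, the sum $x^\kappa+\xi$ is the history of an admissible register with the same exponents as $x^\kappa$.

The module $\Xi$ does not depend on $n$, so it remains to see that it is finitely generated. By the construction above with $\mathcal T$ empty, $\Xi_0$ is the kernel of a surjection onto a free module. It is thus a direct summand of $H^\flat$. Finally, $\eps\Xi_0\subset\Xi\subset\Xi_0$, and $R/\eps R$ is a field.
\end{proof}

\subsection{Assembling the registers}\label{ss:assemble}
We build the sets $A$ and $B$ of registers in four stages. All of the registers are admissible, and all on side $B$ except $*$ have $x^r_{15}=0$.
\begin{enumerate}
\item[(i)] Take the registers of Lemma~\ref{l:span}, for both sides and all $\mathcal T$. Using Lemma~\ref{l:exist}, give each one a {\em partner} with the same exponents, and with the opposite $\psi$ away from the indices $8,\dots,13$. On side $A$ add some {\em reserve} pairs of identical registers, with $\psi=0$ away from these indices. We take $2(r+1)^2$ pairs for each of the patterns $(1,1,1)$, $(1,1,2)$ and $(1,2,1)$ of exponents at the indices $3,5,7$.

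\item[(ii)] The sums of the exponents so far are bounded independently of $n$. Fix $n$, a multiple of $16$ that is large compared with these sums. On each side add a register as in the definition of $x^\kappa$, but with a waiting exponent that brings the sum of the waiting exponents to $n/16$. Then replace every register by $16$ copies of itself.

\item[(iii)] On side $B$ add a single register $*$, obtained from $\psi=0$, with exponent one at index $12$ and zero elsewhere. Prescribe that $x^r_{15}=\eps z'$, and that $x_1=\ell(s)$ at $\eps=1$. Its form $y_{12}=x_1-x_{15}$ vanishes at $\eps=1$ by \eqref{e:ell}, hence so does all of its $y$.

\item[(iv)] On each side add one last register, by the second part of Lemma~\ref{l:exist} with $\kappa=12$ or $13$. Choose its exponents so that $\sum D_t=n$ at every step, except that $\sum D_{(r,15)}=n^2$. At the indices $k=8,\dots,11$ choose its $\psi$ so that $\sum D_t\psi_t\in\eps\Lambda_k$, and start from $\psi=0$ elsewhere. On side $A$, choose the $s'$-part of its $x_{14}^r$ so that the $s'$-part of $\sum x^r_{14}$ is divisible by $\eps$. All of these choices can be made to vanish at $\eps=1$.
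\end{enumerate}
Here and below, an unmarked sum is over all registers of the relevant side. Let $\bar x_A$ and $\bar x_B$, or simply $\bar x$, denote the sums of the histories.

\begin{Lem}\label{l:mean}
One has $\bar x_1\equiv n\eps z\pmod{\eps^2\Lambda_0}$. In each instruction,
\[
\bar x_k\equiv n\eps^kz \pmod{\eps\Lambda_k}\quad(0\le k\le14),
\qquad \bar x_6\equiv n\eps^6z\pmod{\eps^3\Lambda_7}.
\]
Consequently, $y^\circ-m\bar x$ is a history on each side.
\end{Lem}

\begin{proof}
By the use of partners, $\delta_t\bar x=ny_t^\circ$ at the indices $k\le7$ and $k=14$. The same holds modulo $\eps\Lambda_k$ for $8\le k\le 11$, and modulo $\Lambda_k$ for $k=12,13$. This gives the coefficient of $z$ in $\bar x_k$ for $k\le13$.

Write $\bar x_0=nz+\alpha\cdot s$ and $\bar x_1=\eps(nz+\beta\cdot s)$. In instruction $i$ we have $\bar x_0=n(1+\eps^2)\zeta+\bar x_4$ and $\bar x_1=n\eps\zeta+\bar x_3$. Comparing coefficients of $z$ gives $\alpha_i\in\eps^4R$ and $\beta_i\in\eps^2R$. Going forwards, the coefficients of $\tilde s$ in $\bar x_0,\dots,\bar x_{12}$ are divisible by $\eps$. So are those in $\bar x_{13}=ny^\circ_{14}+\bar x_{15}$. The claim for $\bar x_{14}$ follows from that for $\bar x_0$ if $i<r$. If $i=r$, it follows from (iv) and the equality $\delta_{(r,15)}\bar x=n(1-\eps^2)z'$.

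The coefficients of $\tilde s$ in $\bar x_6$ are the $-\alpha_j$. Its coefficient of $z$ is congruent to $n(\eps^6+\eps^8)(1-\eps^2)$, hence to $n\eps^6$, modulo $\eps^{10}$. The last assertion follows from $mn=\eps^{-1}-\eps$, $m\eps\in R$ and $\bar x^r_{15}=\eps z'$.
\end{proof}

\subsection{Balancing at the fifth move}
Fix an instruction. For each of its steps $t$, of index $k$, define the symmetric tensor
\[ Q_k=\sum \delta_tx\otimes y_t=\sum D_t\,y_t\otimes y_t . \]
Put $G_0=n(1-\eps^2)\,z\otimes z$. Let $G_{14}=n(1-\eps^2)\,z'\otimes z'$ if $i<r$, and $G_{14}=Q_{15}$ if $i=r$. Then set
\[
G_k=\begin{cases} G_0-Q_1-\dots-Q_k& \text{for } 1\le k\le4,\\ Q_{k+1}+\dots+Q_{14}+G_{14}& \text{for } 5\le k\le13.\end{cases}
\]

\begin{Lem}\label{l:balance}
The reserve registers can be modified, keeping them admissible and leaving their exponents and $\bar x$ unchanged, so that in every instruction
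\[ \sum x_4\otimes y_5=G_4\qquad\text{and}\qquad\sum x_6\otimes y_5=G_5 . \]
\end{Lem}

\begin{proof}
Let $F_4=\sum x_4\otimes y_5-G_4$ and $F_5=\sum x_6\otimes y_5-G_5$. We first show that both lie in $\mathcal L=\Lambda_7\otimes\Lambda_7$.

Modulo $\mathcal L$, we have $Q_k\equiv n\,y_k^\circ\otimes y_k^\circ$ for $k\le7$, while $G_{14}$ and the later $Q_k$ vanish. Hence
\[ G_4\equiv n\eps^8(1-2\eps^2)\,z\otimes\zeta,\qquad G_5\equiv n\eps^{10}\,z\otimes\zeta. \]
(The term $-2\eps^2$ comes from the special value of $y_4^\circ$.) Modulo $\Lambda_7$, the forms $x_4$ and $x_6$ of a register depend only on its exponents. Partners have opposite $\psi_5\in\Lambda_7$, and all other registers have $\psi_5=0$. Thus $\sum x_4\otimes\psi_5$ and $\sum x_6\otimes\psi_5$ lie in $\mathcal L$. Since $\bar x_4=n\eps^4\zeta-\bar x_6$, Lemma~\ref{l:mean} gives
\[
\sum x_4\otimes y_5\equiv(n\eps^4\zeta-n\eps^6z)\otimes\eps^4\zeta,\qquad
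\sum x_6\otimes y_5\equiv n\eps^6z\otimes\eps^4\zeta .
\]
These agree with $G_4$ and $G_5$, as claimed.

At $\eps=1$, the tensors $G_0$ and (for $i<r$) $G_{14}$ vanish, as do the contributions of the registers from (iii) and (iv). Every other register occurs $16$ times. Therefore $F_4,F_5\in16\mathcal L$.

Take a reserve pair with pattern $(1,D_5,D_7)$, and forms $\varphi,\chi\in\Lambda_7$. Add $\pm\varphi$ to $x_4$ and $\pm\chi$ to $x_6$, with opposite signs in the two registers. To preserve \eqref{e:reg}, add $\mp\varphi$ to $y_3$, $\pm(\varphi+\chi)/D_5$ to $y_5$, and $\pm\chi/D_7$ to $y_7$. The linear terms cancel, and $(F_4,F_5)$ changes by
\[
2\Big(\varphi\otimes\varphi+\frac{\varphi\otimes(\varphi+\chi)}{D_5},\ \ \frac{\chi\otimes(\varphi+\chi)}{D_5}-\frac{\chi\otimes\chi}{D_7}\Big).
\]
Let $f\in\Lambda_7$. For the pattern $(1,1,1)$ and $\chi=f-2\varphi$, the change is
\[ (2\varphi\otimes f,\ \ 2f\otimes\varphi-4\varphi\otimes\varphi). \]
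For the other two patterns, with $\varphi=0$ and $\chi=2f$, the changes are $(0,4f\otimes f)$ and $(0,-4f\otimes f)$.

Use changes of the first kind, with $\varphi$ running through a basis of $\Lambda_7$ and with suitable $f\in8\Lambda_7$, to make $F_4=0$. The sum $F_4+F_5=Q_5-G_4-G_5$ is always symmetric. Thus $F_5$ is now the sum of the $r+1$ terms $-4\varphi\otimes\varphi$ and of a symmetric element of $16\mathcal L$. The latter is a sum of at most $(r+1)^2$ tensors of the form
\[ 8(f\otimes g+g\otimes f)=4(f+g)\otimes(f+g)-4(f-g)\otimes(f-g). \]
Changes of the other two kinds therefore make $F_5=0$. These modifications involve only coordinates belonging to the given instruction, so the instructions can be treated independently.
\end{proof}

\subsection{The matrix}
We now reach the compatibility condition. Altering $y$ at steps where a register is idle does not affect \eqref{e:reg}.

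\begin{Lem}\label{l:gram}
One can alter the $\psi$ of each register, without changing $\psi_t$ at any step where $D_t\neq0$, so that
\begin{equation}\label{e:gram}
\sum_A x\otimes y=\sum_B y\otimes x .
\end{equation}
\end{Lem}

\begin{proof}
By Lemma~\ref{l:mean}, both sides lie in the coset
\[ \mathcal C=m\,\bar x_A\otimes\bar x_B+H_A\otimes H_B . \]
We define a tensor $G\in\mathcal C$, and then make both sides equal to $G$. A tensor has one coordinate for each pair consisting of a coordinate of $H_A$ and one of $H_B$. It also has a {\em component} at each pair of consecutive indices $k,k+1$ of an instruction, obtained by evaluating its two factors at these indices. We require that:
\begin{enumerate}
\item[(a)] in each instruction, the component of $G$ at $k,k+1$ be $G_k$, for $0\le k\le14$;
\item[(b)] the coordinates of $G$ that involve index $5$ be those of $\sum_Ax\otimes y$;
\item[(c)] all remaining coordinates be those of $\sum_By\otimes x$.
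\end{enumerate}
Since the $G_k$ are symmetric, the order of the factors in (a) is immaterial.

These requirements are consistent. Indeed, (a) and (b) agree by Lemma~\ref{l:balance}. The component $G_0$ is the same in all instructions, and for $i<r$ it induces the component $G_{14}$. The only other overlap is that $x_2$ and $x_0$ have the same $\tilde s$-part. This is respected, because $G_0$ and $G_1$ are both multiples of $z\otimes z$.

To see that $G\in\mathcal C$, we compare $G_k$ with $m\,\bar x_k\otimes\bar x_{k+1}$. For $k\le13$, both are congruent to $n\eps^{2k}z\otimes z$ modulo $\Lambda_k\otimes\Lambda_{k+1}$, where $\Lambda_1$ is to be read as $\eps\Lambda_0$. For the second tensor this is Lemma~\ref{l:mean}. For $G_k$ with $k\le4$ it follows from $Q_j\equiv n\,y^\circ_j\otimes y^\circ_j\pmod{\mathcal L}$, where for $j=1$ the error lies in $R\,\eps^{14}z\otimes z$. For $k\ge5$, all terms of $G_k$ after $Q_{k+1}$ lie in $\Lambda_{k+1}\otimes\Lambda_{k+1}$. At index $k+1$ we have $y^\circ_t\in\eps^kz+\eps\Lambda_k$ and $\psi_t\in\Lambda_{k+1}$. Moreover $\sum D_t\psi_t=\delta_t\bar x-ny^\circ_t\in\eps\Lambda_k$ by Lemma~\ref{l:mean}. Expanding $Q_{k+1}$ gives the claim. Finally, for $i=r$ and $k=14$ both tensors are congruent to $z'\otimes z'$ modulo $\Lambda_{14}\otimes R\eps z'$.

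Now write
\[ G-\sum_Ax\otimes y=\sum_u\xi_u\otimes e_u,\qquad \xi_u\in H_A . \]
By (b), $\xi_u=0$ when $u$ belongs to index $5$. Let $t$ be a step of side $A$, of index $k\neq5$. Apply $\delta_t$ to the first factor, and evaluate the second at $t$. On $\sum_Ax\otimes y$ this gives $Q_k$. On $G$ it gives $G_{k-1}-G_k=Q_k$, or $G_{14}=Q_{15}$ if $k=15$. At the waiting step it gives $n\,\zeta\otimes\zeta$ on both. Since the non-zero $(e_u)_t$ are independent, we conclude that $\delta_t\xi_u=0$ for all $t\in\mathcal T(u)$.

By Lemma~\ref{l:span}, $\xi_u$ is an $R$-linear combination of the histories of registers that are idle on $\mathcal T(u)$. Add the coefficients of this combination to the $u$-coordinates of their $\psi$. Doing so for all $u$ makes $\sum_Ax\otimes y=G$.

Side $B$ is treated in the same way; its waiting step gives $n\eps^2\zeta\otimes\zeta$ on both tensors. We need only check that $\xi_u$ may be taken in $H^\flat$. By (c), it does lie there unless $u$ is a coordinate of $x^r_{14}$. In that case $\mathcal T(u)=\{(r,14)\}$. The register $*$ is idle at this step, so we first subtract a multiple of its history.
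\end{proof}

\begin{proof}(of Proposition~\ref{p:real})
Let $\mathsf X_A$ and $\mathsf X_B$ be the matrices whose rows are the coordinates of the histories $x$. Let $\mathsf Y_A$ and $\mathsf Y_B$ be those whose rows are the coordinates of the $y-m\bar x$. All four have entries in $R$, and \eqref{e:gram} says that
\[ \mathsf X_A^t\mathsf Y_A=\mathsf Y_B^t\mathsf X_B=:\mathsf G. \]
By Lemma~\ref{l:span} with $\mathcal T$ empty, and by the presence of $*$, the histories generate $H_A$ and $H_B$. Hence $\mathsf X_A$ and $\mathsf X_B$ have left inverses $\mathsf L_A$ and $\mathsf L_B$ over $R$. The matrix
\[ \Theta=\mathsf Y_A\mathsf L_B+\mathsf L_A^t\mathsf Y_B^t-\mathsf L_A^t\,\mathsf G\,\mathsf L_B \]
satisfies $\Theta \mathsf X_B=\mathsf Y_A$ and $\Theta^t\mathsf X_A=\mathsf Y_B$. Obtain $\Omega$ by adding $m$ to every entry of $\Theta$. The entries of $\eps\Omega$ have constant term $1/n$. Furthermore, $\Omega$ takes the $x$ of side $B$ to the $y$ of side $A$, and $\Omega^t$ takes the $x$ of side $A$ to the $y$ of side $B$.

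Let $a$ be the vector of the forms $x_0$, and $b$ that of the forms $x_1$. Evaluate all forms along a run. By \eqref{e:reg}, the successive vectors of weights are related by $\Omega$-moves, provided that they are non-negative.

When an instruction is ready, each of our finitely many forms in $\Lambda_k$, with $k\le 15$, has value $O(\eps^kz)$. Thus $y_t=\eps^{k-1}z\,(1+O(\eps))$ for $k\le14$, and $y_{(r,15)}=(1/n+O(\eps))z'$. These values are positive for small $\eps$. At a waiting step, $D_ty_t=D_ty_t^\circ\ge0$. Hence no weight increases, except possibly at index $5$. Just before that step, the weight $x_4=D_ty_5-x_6$ is positive, as $D_t\ge1$. Also, every weight decreases strictly at some index in $\{8,\dots,13\}$ of each instruction.

In an infinite run the weights tend to zero, so they are all positive. In a finite run $s'=0$ at the last point, so the step $(r,15)$ leaves the zero vector on side $A$. The vector on side $B$ is then $b^*$. It follows that all weights are non-negative, and that the initial ones are positive. The earlier vectors are non-zero by Lemma~\ref{l:mean}.
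\end{proof}

\section{Domination of conjugates and equal moduli}\label{s:dom}

Let $p\ge 7$ be prime, $\K=\mathbb Q(\cos\pi/p)$, and $d=[\K:\mathbb Q]=(p-1)/2$. The adjacency matrix of a path on $d$ vertices with a loop at one end has as its eigenvalues the conjugates of $2\cos(\pi/p)$. This matrix defines a ring homomorphism $M$ from $\mathcal O_\K=\mathbb Z[2\cos\pi/p]$ to the symmetric $d\times d$ integer matrices. It has a positive eigenvector $v\in\K^d$, and $M(\omega)v=\omega v$ for all $\omega$.

As $\sigma$ runs through the embeddings of $\K$ into $\mathbb R$, the conjugate vectors $v^\sigma$ form an orthogonal basis, and
\[ M(\omega)=\sum_\sigma\omega^\sigma\,\frac{v^\sigma (v^\sigma)^t}{v^\sigma\cdot v^\sigma}. \]
Thus all entries of $M(\omega)$ are positive once $\omega$ is positive and sufficiently large compared with its other conjugates.

\begin{proof}(of Theorem~\ref{t:direction})
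Apply Lemma~\ref{l:sim} and Proposition~\ref{p:real} to a machine for $E$. Let $\Delta$ bound the degrees of the entries of $\eps\Omega$, and take $p$ so large that $d>2\Delta$. By Dirichlet's unit theorem, there is a unit $\rho>1$ of $\K$ with
\[ \rho^{-2/d}\le|\rho^\sigma|\le1\qquad\text{for all }\sigma\ne\mathrm{id}. \]
Replace $\rho$ by a high power that is congruent to $1$ modulo the denominators of all coefficients in $\Omega$, and put $\eps=1/\rho$. Since elements of $R$ take integer values at $1$, the entries of $\Omega$ now lie in $\mathcal O_\K$. As the power grows they are asymptotic to $\rho/n$, whereas their other conjugates are $O(\rho^{2\Delta/d})$. We fix a power for which Proposition~\ref{p:real} applies and the block matrix
\[ N=\big(M(\Omega_{ij})\big)_{i\in A,\ j\in B} \]
has positive integer entries.

We have $N(b\otimes v)=(\Omega b)\otimes v$ and $N^t(a\otimes v)=(\Omega^ta)\otimes v$, so $\Omega$-moves give $N$-moves. Evaluate $a$ and $b$ at the $k$-th point of Lemma~\ref{l:sim}, and let
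\[ S_k=S(a\otimes v,\ b\otimes v). \]
This sequence is computable. If $k\notin E$, then by Lemma~\ref{l:moves} there is no closed trajectory of slope one.

Suppose that $k\in E$. By the same lemma, $S_k$ decomposes into $d$ bands of slope one, with fluxes $\lambda v_1,\dots,\lambda v_d$, where $\lambda$ is a power of $\eps$. Let $\gamma_l$ be their core curves, and put $L_l=\int_{\gamma_l}dx$. With a suitable sign convention, the class of $\eta=dx-dy$ in $H^1(S_k;\K)$ is Poincar\'e dual to $\sum_l\lambda v_l\gamma_l$. Apply an embedding $\sigma$ to this relation, and pair with $dx$. We find
\[ \lambda^\sigma\sum_l v_l^\sigma L_l=\int_{S_k}\eta^\sigma\wedge dx . \]
The class $\eta^\sigma$ is represented by a form with constant coefficients on each rectangle. A rectangle contributes to the integral the product of its width and the $\sigma$-conjugate of its height. Hence
\[ \int_{S_k}\eta^\sigma\wedge dx=(a\otimes v)^\sigma\cdot N(b\otimes v)=(a^\sigma\cdot\Omega b)\,(v^\sigma\cdot v). \]
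This vanishes for $\sigma\ne\mathrm{id}$. The vector $(L_l)$ is therefore proportional to $v$, and thus to the vector of fluxes. The bands have equal modulus.
\end{proof}

The case $\sigma=\mathrm{id}$ gives the constant of proportionality. One twist in each band, in the appropriate sense, has derivative
\begin{equation}\label{e:twist}
\begin{pmatrix}x\\y\end{pmatrix}\mapsto\begin{pmatrix}x\\y\end{pmatrix}+w\,(x-y)\begin{pmatrix}1\\1\end{pmatrix},
\qquad w=\frac{\mathrm{area}(S_k)}{\lambda^2\,(v\cdot v)} .
\end{equation}
Here only the unit $\lambda$ depends on the course of the computation.

\section{Undecidability}\label{s:und}

It remains to exclude all affine symmetries other than these twists. The intersection matrix $N$ of the horizontal and vertical core curves has rank at least $d$, so $S_k$ is not a torus. Fix a rectangle whose lower left corner $o$ is singular. Let $\theta$ be the length of its shorter side divided by $\sqrt2$, and let $o'=o+(\theta,\theta)$. Since $\K$ is unramified at $2$, we have $\theta\notin\K$.

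Slit two copies of $S_k$ along the segment from $o$ to $o'$, and glue them crosswise. The resulting surfaces $X_k$ are given over $\mathbb L=\K(\sqrt2)$, form a computable sequence, and lie in a single stratum.

\begin{Lem}\label{l:rigid}
Let $Y$ and $Y'$ be connected unramified covers of $X_k$, of the same finite degree. Any orientation preserving affine diffeomorphism $Y\to Y'$ takes points over $o'$ to points over $o'$. Its derivative is unipotent and fixes $(1,1)$.
\end{Lem}

\begin{proof}
The absolute periods of $Y$ and of $Y'$ lie in $\K^2$ and span the plane, and the two areas agree. Hence the derivative $g$ lies in $\SL_2(\K)$.

Call two singularities related if the paths joining them have holonomy in $\K^2$. Our map respects this relation, and there are two classes. One consists of the points over $o'$, all of cone angle $4\pi$. The other contains the points over $o$, of cone angle at least $8\pi$. Each class is therefore preserved. It follows that $\theta\,(g-I)(1,1)\in\K^2$. As $\theta\notin\K$, the vector $(1,1)$ is fixed.
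\end{proof}

\begin{proof}(of Theorem~\ref{t:group})
By Lemma~\ref{l:rigid}, $\Gamma(X_k)$ is a discrete subgroup of the unipotent group fixing $(1,1)$. It is thus trivial or infinite cyclic. If it is non-trivial, then $X_k$ has closed trajectories of slope one. These project to $S_k$, and so $k\in E$.

Conversely, suppose that $k\in E$. The slit lies on a trajectory through a corner, so it is disjoint from the bands of $S_k$. Hence $X_k$ decomposes into $2d$ cylinders of equal modulus, and $\Gamma(X_k)$ contains the parabolic element \eqref{e:twist}. For the last assertion of the theorem, take $E$ to be non-recursive.
\end{proof}

\begin{proof}(of Theorem~\ref{t:equiv})
Let $E$ be non-recursive. Given $k$, search for a prime $\mathfrak p$ of $\K$ of degree one at which the following are all units: the side lengths of the rectangles of $S_k$, the circumferences of its rows and columns, its area, and $v\cdot v$. Reducing the periods of $dx$ and of $dy$ modulo $\mathfrak p$ gives two homomorphisms of $\pi_1(X_k)$ onto the prime field $\mathcal O_\K/\mathfrak p$. Let $Y_k$ and $Y_k'$ be the corresponding cyclic covers. They can be computed from $k$. We show that they are affinely equivalent if and only if $k\in E$.

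If $k\in E$, let $\Phi$ be the affine diffeomorphism of $X_k$ with derivative \eqref{e:twist}. Since $\lambda$ is a unit, $w$ is invertible modulo $\mathfrak p$. Choose an integer $j$ with $jw\equiv-1$. Then
\[ (\Phi^j)^*dx=dx+jw\,(dx-dy)\equiv dy\pmod{\mathfrak p}, \]
so $\Phi^j$ lifts to an affine diffeomorphism between the two covers.

Conversely, let $f:Y_k\to Y_k'$ be an orientation preserving affine diffeomorphism, with derivative $g$. Suppose that $g=I$, and let $\pi,\pi'$ be the projections of the two covers to $S_k$. By Lemma~\ref{l:rigid}, the maps $\pi$ and $\pi'\circ f$ agree at a point over the regular point $o'$. Both are local translations away from the singularities, so they agree near this point, and hence everywhere. But a closed vertical trajectory of $S_k$ that avoids the slit has a closed lift to $Y_k$ and none to $Y_k'$. Thus $g\ne I$, and $g$ has infinite order by Lemma~\ref{l:rigid}.

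The surfaces $X_k$, $Y_k$ and $Y_k'$ have the same set of saddle connection vectors, which is therefore preserved by $g$. By Section~\ref{ss:flat}, there are only finitely many distinct surfaces among the $g^j\cdot X_k$. Hence a non-trivial power of $g$ lies in $\Gamma(X_k)$, and $k\in E$ by Theorem~\ref{t:group}.
\end{proof}

\begin{thebibliography}{HMSZ}

\bibitem[AS]{AS} P. Arnoux and T. A. Schmidt, {\em Veech surfaces with non-periodic directions in the trace field}, J. Mod. Dyn. 3 (2009).

\bibitem[Bo]{Bo} J. Bowman, {\em Teichm\"uller geodesics, Delaunay triangulations, and Veech groups}, in: Teichm\"uller theory and moduli problem, Ramanujan Math. Soc. Lect. Notes Ser. 10, 2010.

\bibitem[BJ]{BJ} S. A. Broughton and C. Judge, {\em Ellipses in translation surfaces}, Geom. Dedicata 157 (2012).

\bibitem[Ca]{Ca} K. Calta, {\em Veech surfaces and complete periodicity in genus two}, J. Amer. Math. Soc. 17 (2004).

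\bibitem[CS]{CS} K. Calta and J. Smillie, {\em Algebraically periodic translation surfaces}, J. Mod. Dyn. 2 (2008).

\bibitem[Co]{Co} J. H. Conway, {\em Unpredictable iterations}, Proceedings of the Number Theory Conference, Boulder, 1972.

\bibitem[ESS]{ESS} B. Edwards, S. Sanderson and T. A. Schmidt, {\em Canonical translation surfaces for computing Veech groups}, arXiv:2012.12444.

\bibitem[HMSZ]{HMSZ} P. Hubert, H. Masur, T. A. Schmidt and A. Zorich, {\em Problems on billiards, flat surfaces and translation surfaces}, in: Problems on mapping class groups and related topics, Proc. Sympos. Pure Math. 74, 2006.

\bibitem[HS]{HS} P. Hubert and T. A. Schmidt, {\em Diophantine approximation on Veech surfaces}, Bull. Soc. Math. France 140 (2012); arXiv:1010.3475.

\bibitem[KS]{KS} R. Kenyon and J. Smillie, {\em Billiards on rational-angled triangles}, Comment. Math. Helv. 75 (2000).

\bibitem[MS]{MS} H. Masur and J. Smillie, {\em Hausdorff dimension of sets of nonergodic measured foliations}, Ann. of Math. 134 (1991).

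\bibitem[Mc]{Mc} C. T. McMullen, {\em Teichm\"uller geodesics of infinite complexity}, Acta Math. 191 (2003).

\bibitem[Mi]{Mi} M. Minsky, {\em Computation: finite and infinite machines}, Prentice-Hall, 1967.

\bibitem[Mu]{Mu} R. E. Mukamel, {\em Fundamental domains and generators for lattice Veech groups}, Comment. Math. Helv. 92 (2017).

\bibitem[P]{P} R. C. Penner, {\em A construction of pseudo-Anosov homeomorphisms}, Trans. Amer. Math. Soc. 310 (1988).

\bibitem[Sc]{Sc} G. Schmith\"usen, {\em An algorithm for finding the Veech group of an origami}, Experiment. Math. 13 (2004).

\bibitem[SW]{SW} J. Smillie and B. Weiss, {\em Characterizations of lattice surfaces}, Invent. Math. 180 (2010).

\bibitem[TW]{TW} H. Tan and X. Wang, {\em Discrete-time reachability in parametric timed automata is undecidable with two clocks and two parameters}, arXiv:2612.39773.

\bibitem[Th]{Th} W. P. Thurston, {\em On the geometry and dynamics of diffeomorphisms of surfaces}, Bull. Amer. Math. Soc. 19 (1988).

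\bibitem[V]{V} W. A. Veech, {\em Teichm\"uller curves in moduli space, Eisenstein series and an application to triangular billiards}, Invent. Math. 97 (1989).

\bibitem[We]{We} C. Wei{\ss}, {\em Twisted Teichm\"uller curves}, arXiv:1208.1895.

\bibitem[Wi]{Wi} K. Winsor, {\em Hecke triangle groups and special hyperbolic elements}, arXiv:2605.30064.

\end{thebibliography}

\end{document}
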